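\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\di}{\partial}
\newcommand{\dibar}{\overline\partial}
\newcommand{\e}{\epsilon}
\newcommand{\bs}{\setminus}
\DeclareMathOperator{\capa}{cap}
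\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Stein structures and proper holomorphic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a continuous map $X\to Y$ between Stein manifolds with
$\dim X<\dim Y$ becomes proper and holomorphic after a homotopy of the map and
of the Stein structure on $X$. If the map is proper to begin with, the homotopy
can be chosen proper. The bound on the dimension is optimal. The result holds
for compact families, and for every target having an exhaustion function with
more than $\dim X$ positive Levi eigenvalues. In this form it contains the soft
Oka principle of Forstneri\v c and Slapar for maps from Stein manifolds to
arbitrary complex manifolds. If $Y$ is Stein and has the density property, a
single map requires no change of the complex structure. In particular, every
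Stein manifold of dimension $n$ has a proper pluriharmonic map to $\R^{n+1}$.
\end{abstract}
\maketitle

\section{Introduction}
A homotopy of maps $X\to Y$ is {\em proper} if it is proper as a map
$X\times[0,1]\to Y$. We say that a complex manifold $Y$ satisfies
{\em condition} $(L_n)$ if it has a smooth exhaustion function
$\sigma\colon Y\to\R$ whose Levi form has at least $n+1$ positive eigenvalues
at every point. Every Stein manifold of dimension $>n$ does so. Our main result,
stated in full as Theorem \ref{T8.1}, is the following.

\begin{theorem}\label{Main1}
Let $(X,J)$ be a Stein manifold of dimension $n\ge1$. Let $Y$ be a Stein
manifold of dimension $>n$, or any complex manifold satisfying $(L_n)$.
\begin{itemize}
\item[(i)] For every continuous map $f\colon X\to Y$ there are a Stein structure
$\wt J$ on $X$, Stein homotopic to $J$, and a proper $\wt J$-holomorphic map
$\wt f\colon X\to Y$ homotopic to $f$.
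\item[(ii)] If $f$ is proper, the homotopy from $f$ to $\wt f$ can be chosen
proper.
\end{itemize}
Part (ii) also holds, with a single structure $\wt J$, for a proper family
$f\colon X\times P\to Y$ with parameter in a compact Hausdorff space $P$.
\end{theorem}

Forstneri\v c and Slapar \cite[Theorem 1.1]{FS} proved that a continuous map from
a Stein manifold to any complex manifold $Y$ can be made holomorphic by deforming
the map and the complex structure of the source. This is the {\em soft Oka
principle}. For $n=2$ their proof also changes the smooth structure.
Cieliebak and Eliashberg \cite[Chapter 8]{CE} refined the construction so that
the deformation is a Stein homotopy. We claim no novelty for this feature of
Theorem \ref{Main1}, or for the absence of exotic structures. The soft Oka
principle is recovered by applying Theorem \ref{Main1} to the proper map
$(f,\rho)\colon X\to Y\times\C^{n+1}$, where $\rho\colon X\to\R\subset\C^{n+1}$
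is an exhaustion function. Indeed, $Y\times\C^{n+1}$ satisfies $(L_n)$ for
every $Y$.

What is new is properness in the whole range of dimensions, together with control
of the proper homotopy class. The soft Oka principle for proper maps to a general
Stein manifold was known for $\dim Y>2n$, where one even gets embeddings
\cite[Theorem 5.1]{Fsurvey}. See Ritter \cite{Ri} for curves in $(\C^*)^2$,
and \cite{AF} for families of proper maps from Riemann surfaces to Euclidean
spaces.

The main step concerns a fixed domain in the source.

\begin{theorem}\label{Main2}
Let $D$ be a compact, smoothly bounded, strongly pseudoconvex domain in a Stein
manifold of dimension $n$, and let $Y$ satisfy $(L_n)$. Every holomorphic map
$f\colon D\to Y$ is a limit, uniformly on compacts in $\mathring D$, of proper
holomorphic maps $\mathring D\to Y$. These can be chosen in any proper homotopy
class contained in the homotopy class of $f$.
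\end{theorem}

For instance, the ball of $\C^n$ maps properly holomorphically to every Stein
manifold of dimension $n+1$. The closest earlier result is that of Drinovec
Drnov\v sek and Forstneri\v c \cite[Theorem 1.1]{DF}, which builds on work of
Stens\o nes \cite{St}, Hakim \cite{Ha} and Dor \cite{Dor1,Dor2}. They obtain
approximation by proper maps when $\sigma$ has at least $2n$ positive Levi
eigenvalues. They also obtain it when $\sigma$ has $n+1$ such eigenvalues and no
critical points of index $>2(\dim Y-n)$. Either assumption lets one move
$f(\di D)$ off the stable discs of $\sigma$ by general position. In the remaining
cases the intersections are stable, and our task is to remove them.

For sufficiently flexible targets the complex structure can be kept on every
Stein source.

\begin{theorem}\label{Main3}
Let $X$ be a Stein manifold, and let $Y$ be a Stein manifold with the density
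property such that $\dim Y>\dim X$. Every continuous map $X\to Y$ is homotopic
to a proper holomorphic map. Every proper continuous map $X\to Y$ is properly
homotopic to a proper holomorphic map.
\end{theorem}

The first assertion was proved for $\dim Y>2\dim X$ by Andrist, Forstneri\v c,
Ritter and Wold \cite{AFRW}, who left the range
$\dim X<\dim Y\le 2\dim X$ open. Forstneri\v c \cite{Fimm} settled the case
$\dim Y=2\dim X$. Those results give proper pluriharmonic maps to $\R^{2n}$, and
we can now reach the smallest dimension possible by this method.

\begin{corollary}\label{Cor}
Every Stein manifold $X$ of dimension $n$ has a holomorphic map to $\C^{n+1}$
whose real part $X\to\R^{n+1}$ is proper. No holomorphic map $X\to\C^n$ has a
proper real part.
\end{corollary}

The following examples show that condition $(L_n)$ in Theorem \ref{Main1} is sharp.

\begin{example}\label{Ex}
(a) Let $Y=(\C^*)^n\times Z$, where $Z$ is any compact complex manifold, possibly
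a point. Then $Y$ has an exhaustion function with $n$ positive Levi eigenvalues,
and there are proper continuous maps $\R^{2n}\to Y$. Suppose that some Stein
structure on $\R^{2n}$ had a proper holomorphic map to $Y$, hence to $(\C^*)^n$.
The lift to the universal covering $\C^n$ would be proper, hence finite and
surjective. The fibres of the map to $(\C^*)^n$ would then be noncompact, a
contradiction.

(b) The total space $Y$ of $\cO(-1)^{\oplus n}\to\C\mathbb P^1$ has dimension
$n+1$ and has an exhaustion function which is strongly plurisubharmonic outside a
compact set. Map $\C^n$ onto a fibre by an orientation reversing real linear
isomorphism. The intersection number with the zero section is $-1$, and it is
preserved by proper homotopies. A proper holomorphic map from a Stein manifold
meets the zero section at finitely many points, each of positive multiplicity.
So in (ii) it is not enough to assume the Levi condition near infinity.
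\end{example}

{\em Organization of the paper.}
In \S2 we collect the results used without proof. In \S3 and \S4 we lift
$f(\di D)$ through noncritical levels. This is the method of \cite{DF}, but we
need it for a function $\sigma$ that depends on the point of $\di D$, so we give
complete proofs. The new argument is in \S5 and \S6. Given a homotopy which takes
$f(\di D)$ above a critical level, the points of $\di D$ that must cross the
stable disc form a set of dimension at most $n-1$. This is the dimension of
Legendrian submanifolds of $\di D$, and these are peak sets. We can therefore
carry out the homotopy holomorphically on such a set. At all other points we
displace the critical point of $\sigma$ slightly, in a direction depending on the
point of $\di D$, after which the noncritical case applies. Handles in the source
are attached in \S7, and the theorems are proved in \S8.

\section{Preliminaries}
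The manifolds $X$ and $Y$ are connected, $n=\dim X\ge1$ and $N=\dim Y$.
We fix a complete Riemannian metric on $Y$, with distance function $d$. Two
sufficiently close maps with values near a compact set are joined by the
homotopy along shortest geodesics. We write $Y^c=\{\sigma>c\}$.

A {\em Stein homotopy} on $X$ will mean a smooth path of Stein structures $J_t$
such that $X$ is exhausted by compact smooth domains which are strongly
$J_t$-pseudoconvex for all $t\in[0,1]$.

Throughout, $P$ is a compact Hausdorff space. For $A\subset X$ we write
$A_P=A\times P$, and we denote points of $A_P$ by $x=(z,p)$. A {\em holomorphic
$P$-map} on a compact set $A$ is a continuous map on $U_P$, for some open set
$U\supset A$, which is holomorphic in $z$.

In \S\S3--6, $D$ is a compact, smoothly bounded, strongly pseudoconvex domain in
a Stein manifold of dimension $n$. It may be disconnected. We write
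$D=\{\rho\le0\}$, where $\rho$ is a strongly plurisubharmonic defining function on
a neighborhood of $D$, and we put $\di D_P=\di D\times P$. We use the following
known results.

\smallskip\noindent
(A) There is a bounded linear solution operator for $\dibar$ from continuous
$\dibar$-closed $(0,1)$-forms on $D$ to $\cC^{1/2}(D)$. On the domains
$\{\rho\le r\}$, with $r\ge0$ small, these operators can be chosen with uniformly
bounded sup norms. Continuous functions on $D$ which are holomorphic in
$\mathring D$ are uniform limits of functions holomorphic on $D$. See \cite{HL}
and \cite[Chapter 2]{Fbook}.

\smallskip\noindent
(B) A neighborhood of $D$ embeds holomorphically in some $\C^M$ so that
$\mathring D\subset G$ and $\di D\subset\di G$, where $G$ is a bounded smooth
strongly convex domain (Forn\ae ss \cite{Fo}). We apply this to each component of
$D$ separately.

\smallskip\noindent
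(C) The image of a compact set under a smooth complex tangential immersion of an
open subset of $\R^m$ into $\di G$ is a peak set. That is, some continuous
function $g$ on $\overline G$, holomorphic in $G$, equals $1$ on this image and
satisfies $|g|<1$ elsewhere (see Rudin \cite{Ru}).

\smallskip\noindent
(D) Legendrian immersions into a contact manifold satisfy the parametric
$\cC^0$-dense h-principle (\cite{Gr}, \cite[Chapter 16]{EM}). A contact bundle is
trivial over a cube. Hence every continuous map $I^{n-1}\times I^l\to\di D$,
where $I$ is a compact interval, is a uniform limit of continuous families of
Legendrian immersions $I^{n-1}\to\di D$ with parameter in $I^l$.

\smallskip\noindent
(E) Let $K_0\subset K$ be compact $\cO(Z)$-convex sets in a Stein manifold $Z$,
where $K\bs K_0$ is a totally real submanifold, possibly with boundary. A
continuous map to $Y$ defined near $K_P$, which is a holomorphic $P$-map on $K_0$,
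is a uniform limit on $K_P$ of holomorphic $P$-maps on $K$
\cite[Theorem 4.1]{FS}.

\smallskip
A small perturbation makes $\sigma$ a Morse function with distinct critical
values and preserves $(L_n)$. At a critical point, let $E$ be a complex
$(n+1)$-plane on which the Levi form is positive. A real subspace of $E$ on which
the Hessian is $\le0$ contains no complex line, so it has dimension $\le n+1$.
Therefore
\begin{equation}\label{index}
\text{the Hessian of $\sigma$ has at least $n+1$ positive eigenvalues.}
\end{equation}

\begin{lemma}\label{L2.1}
If $X$ is Stein and $Y$ satisfies $(L_n)$, then every continuous map
$f\colon X\to Y$ is homotopic to a proper map.
\end{lemma}

\begin{proof}
Take $\sigma$ Morse, and choose regular values $a_0<a_1<\cdots\to\infty$ with
$a_0<\min\sigma$. By \eqref{index}, the set $\{\sigma\ge a_j\}$ is obtained up to
homotopy from $\{\sigma\ge a_{j+1}\}$ by attaching cells of dimension $\ge n+1$.
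The manifold $X$ has the homotopy type of a CW complex of dimension $\le n$.
Hence there is a map $F\colon X\times[0,\infty)\to Y$ with $F(\cdot,0)=f$ and
$\sigma\circ F\ge a_j$ on $X\times[j,\infty)$ for all $j$. If $\rho\ge0$ is an
exhaustion function on $X$, then $z\mapsto F(z,\rho(z))$ is proper and homotopic
to $f$.
\end{proof}

\section{Holomorphic maps concentrated near the boundary}
The first lemma is related to the estimates for sums of peak functions in
\cite{Dor1,DF} and to Donaldson's quantitative transversality \cite{Don}. We
derive it from the Lov\'asz local lemma \cite[Chapter 5]{AS}, which reads as
follows. Suppose that each of finitely many events has probability $\le\pi$ and
is mutually independent of all but at most $m$ of the others. If
$e\pi(m+1)\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{L3.1}
There are $\eta>0$ and holomorphic maps $s_k\colon D\to\C^n$, $k\ge1$, such that
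$|s_k|\le1$ on $D$, $|s_k|\ge\eta$ on $\di D$, and $s_k\to0$ uniformly on
compacts in $\mathring D$.
\end{lemma}

\begin{proof}
Embed $D$ as in (B). Let $\nu(\zeta)$ be the outer unit normal to $\di G$, and
put $\phi_\zeta(z)=\langle\zeta-z,\nu(\zeta)\rangle$, using the Hermitian product.
Below, $c$ and $C$ denote positive constants depending only on $D$ and $G$.
For $\zeta\in\di D$ we have
\[
c|z-\zeta|^2\le\re\phi_\zeta(z)\le C|z-\zeta|^2\quad(z\in\di D),\qquad
\re\phi_\zeta(z)\ge\mathrm{dist}(z,\di G)\quad(z\in D).
\]
Let $\Lambda\subset\di D$ be a maximal $1/k$-separated set. A ball of radius
$R/k$, $R\ge1$, contains at most $CR^{2n-1}$ points of $\Lambda$. The sets
$B_\zeta=\{z\in\di D:|z-\zeta|\le1/k\}$, $\zeta\in\Lambda$, cover $\di D$. Put
\[
g_\zeta=e^{-k^2\phi_\zeta},\qquad s=\sum_{\zeta\in\Lambda}w_\zeta g_\zeta,
\]
where the $w_\zeta$ are independent and uniformly distributed in the unit ball of
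$\C^n$. For every choice of coefficients we have $|s|\le C$ on $\di D$, hence on
$D$. Also $|s(z)|\le Ck^{2n-1}e^{-k^2\mathrm{dist}(z,\di G)}$ on $D$. It remains to
find coefficients for which $|s|$ is bounded below on $\di D$, uniformly in $k$.

On $B_\zeta$ we have $|g_\zeta|\ge c$ and
$|g_\xi/g_\zeta|\le Ce^{-ck^2|\xi-\zeta|^2}$. The affine function
$\phi_\xi-\phi_\zeta$ has gradient of norm at most $C|\xi-\zeta|$. Thus the
Lipschitz constant of $g_\xi/g_\zeta$ on $B_\zeta$ is at most
$Ck^2|\xi-\zeta|e^{-ck^2|\xi-\zeta|^2}$. For $R\ge1$ set
\[
S_\zeta=\sum_{\xi\in\Lambda,\ |\xi-\zeta|\le R/k}w_\xi\,g_\xi/g_\zeta .
\]
Summing the estimates shows that $S_\zeta$ is $Ck$-Lipschitz on $B_\zeta$ and that
$|s/g_\zeta-S_\zeta|\le Ce^{-cR^2}$ there.

Let $\theta=R^{-2n}$, and let $E_\zeta$ be the event
$\min_{B_\zeta}|S_\zeta|<2\theta$. Fix all coefficients other than $w_\zeta$. Then
$E_\zeta$ says that $w_\zeta$ lies within $2\theta$ of the image of $B_\zeta$ under
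the fixed $Ck$-Lipschitz map $w_\zeta-S_\zeta$. The set $B_\zeta$ is covered by
$C\theta^{1-2n}$ sets of diameter $\le\theta/k$. So $w_\zeta$ must lie in a set of
volume at most $C\theta^{1-2n}\theta^{2n}$, and $E_\zeta$ has probability at most
$C\theta$.

The event $E_\zeta$ is mutually independent of the events $E_\xi$ with
$|\xi-\zeta|>2R/k$, which leaves at most $CR^{2n-1}$ others. Fix $R$, independent
of $k$, so large that the local lemma applies and $Ce^{-cR^2}<\theta$. For some
choice of coefficients no $E_\zeta$ occurs, and then $|s|\ge c\theta$ on $\di D$.
Dividing $s$ by a constant gives $s_k$.
\end{proof}

The next lemma expresses the tightness of the algebra of $D$, in the sense of
Cole and Gamelin \cite{CG}.

\begin{lemma}\label{L3.2}
Given $a\in\cC(D_P)$ and $\e>0$, there are a compact set $L\subset\mathring D$ and
$\delta>0$ with the following property. If $u$ is a holomorphic $P$-function on $D$
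with $|u|\le2$ on $D_P$ and $|u|\le\delta$ on $L_P$, then $|v-au|<\e$ on $D_P$ for
some holomorphic $P$-function $v$ on $D$.
\end{lemma}

\begin{proof}
Each function $a(\cdot,p)$ is uniformly close to one of finitely many smooth
functions. Solutions for individual values of $p$ can be patched by a partition
of unity on $P$. So we may assume that $P$ is a point and $a$ is smooth.

If the claim fails, there is a bounded sequence $u_k$ of holomorphic functions on
$D$, tending to $0$ on compacts in $\mathring D$, such that $au_k$ stays at
distance $\ge\e$ from the holomorphic functions. By (A) we can solve
$\dibar w_k=u_k\dibar a$ with $w_k$ bounded in $\cC^{1/2}(D)$. A subsequence of
$w_k$ converges uniformly to a function $w$ with $\dibar w=0$. The functions
$au_k-w_k+w$ are continuous on $D$ and holomorphic in $\mathring D$, and their
distance from $au_k$ tends to $0$. This contradicts the approximation statement
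in (A).
\end{proof}

We shall perturb maps to $Y$ in a coordinate chart and correct the result by
gluing sprays, as in \cite{DF} and \cite[Chapter 5]{Fbook}.

\begin{lemma}\label{L3.3}
Let $f$ be a holomorphic $P$-map from $D$ to $Y$. Let $U\subset Y$ be a chart,
identified with an open set in $\C^N$, and let $S\subset D_P$ be compact with
$f(S)\subset U$. Let $u_k\colon D_P\to\C^N$ be continuous maps vanishing outside
$S$. Assume that the sets $(f+u_k)(S)$ lie in a fixed compact subset of $U$, and
that $\sup_{D_P}|u_k-v_k|\to0$ for some holomorphic $P$-maps $v_k$ on $D$. Then there
are holomorphic $P$-maps $f_k$ from $D$ to $Y$ with
$\sup_{D_P}d(f_k,f+u_k)\to0$. Here $f+u_k$ means $f$ outside $S$.
\end{lemma}

\begin{proof}
Let $D'$ be a slightly larger domain on which $f$ is holomorphic. By Siu's theorem
\cite{Siu}, the graph of each $f(\cdot,p)$ over $D'$ has a Stein neighborhood in
$X\times Y$. Choose finitely many such neighborhoods $\Omega_i$ and functions
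$\lambda_i\in\cC(P)$ with $\sum\lambda_i^2=1$, such that $\Omega_i$ contains the
graphs for all $p\in\mathrm{supp}\,\lambda_i$. On $\Omega_i$ choose finitely many
holomorphic vector fields $V_{ij}$ spanning the pullback of $TY$. Let $R_i$ be a
holomorphic right inverse of the bundle map
$(t_{ij})_j\mapsto\sum_jt_{ij}V_{ij}$.

Apply to $(z,f(z,p))$ the flows of all the $V_{ij}$ in succession, for times
$\lambda_i(p)t_{ij}$. This gives a continuous map $\gamma(x,t)\in Y$, defined for
$x\in D'_P$ and small $t=(t_{ij})$. It is holomorphic in $(z,t)$, and
$\gamma(x,0)=f(x)$. The map $R(x)=\bigl(\lambda_i(p)R_i(z,f(x))\bigr)_i$ is a right
inverse of $\di_t\gamma(x,0)$.

Choose an open set $A\supset S$ in $D'_P$ with $f(\overline A)\subset U$. Choose a
function $\chi$ with compact support in $A$ which equals $1$ near $S$ and is
continuous together with its first $z$-derivatives. Let $B$ be an open
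neighborhood of $\mathrm{supp}(1-\chi)$ with $\overline B\cap S=\emptyset$.
Take $D_k=\{\rho\le r_k\}$ with $r_k>0$ tending to $0$ fast enough, and let
$A_k$, $B_k$ be the parts of $A$, $B$ in $D_k\times P$. Then $v_k$ is holomorphic on
$D_k$, $\sup_{B_k}|v_k|\to0$, and for large $k$ the sets $(f+v_k)(A_k)$ lie in a
fixed compact subset of $U$.

Let $\cH_k$ be the Banach space of bounded continuous vector valued functions on
$A_k\cap B_k$ which are holomorphic in $z\in\mathring D_k$. For $h\in\cH_k$, solve
$\dibar w=h\dibar\chi$ on $D_k$ by the operator in (A), for each $p$. Put
\[
\cA h=(\chi-1)h-w\ \text{ on }A_k,\qquad \cB h=\chi h-w\ \text{ on }B_k .
\]
These functions are continuous and holomorphic in $z$, and $\cB h-\cA h=h$. The
operators $\cA$ and $\cB$ are bounded uniformly in $k$. For small $\C^N$-valued
$h\in\cH_k$, define in the chart $U$
\[
\Phi(h)=\gamma(\cdot,\cB Rh)-\gamma(\cdot,\cA Rh).
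\]
Then $\Phi(0)=0$ and $\Phi'(0)=\mathrm{Id}$, and $\Phi$ is holomorphic and uniformly
bounded on a ball of radius independent of $k$. By the inverse function theorem,
for large $k$ the equation $\Phi(h_k)=v_k$ has a solution, and $\|h_k\|\to0$.
The maps $\gamma(\cdot,\cA Rh_k)+v_k$ on $A_k$ and $\gamma(\cdot,\cB Rh_k)$ on $B_k$
agree on $A_k\cap B_k$. Together they define $f_k$.
\end{proof}

\section{Lifting the boundary through noncritical levels}
For a function independent of $x$, and without parameters, the following lemma is
essentially contained in \cite{DF}.

\begin{lemma}\label{L4.1}
Let $x\mapsto\sigma_x$ be a continuous map $D_P\to\cC^\infty(Y)$, and let $a<b$.
Assume that
\[
\Sigma=\{(x,y)\in D_P\times Y: a\le\sigma_x(y)\le b\}
\]
is compact. Assume also that for $(x,y)\in\Sigma$ the function $\sigma_x$ is
noncritical at $y$ and has at least $n+1$ positive Levi eigenvalues there. Let $f$
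be a holomorphic $P$-map from $D$ to $Y$ with $\sigma_x(f(x))>a$ on $\di D_P$. Given
a compact set $K\subset\mathring D$ and $\e>0$, there is a homotopy
$f_t\colon D_P\to Y$ from $f_0=f$ to a holomorphic $P$-map $f_1$ such that
\begin{itemize}
\item[(i)] $\sigma_x(f_1(x))>b-\e$ on $\di D_P$,
\item[(ii)] $\sigma_x(f_t(x))>\sigma_x(f(x))-\e$ on $D_P$ for all $t$,
\item[(iii)] $d(f_t,f)<\e$ on $K_P$ for all $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, in a holomorphic chart on $Y$, write
\[
\sigma_x(y+v)=\sigma_x(y)+2\re\bigl(\ell(v)+q(v)\bigr)+\cL(v)+O(|v|^3).
\]
Here $\ell\ne0$ is complex linear, $q$ is a holomorphic quadratic form and $\cL$ is
the Levi form, all depending continuously on $(x,y)$. The kernel of $\ell$ contains
an $n$-plane on which $\cL$ is positive. So we can choose locally, continuously in
$(x,y)$, a linear map $A\colon\C^n\to\ker\ell$ with $\cL\circ A$ positive definite
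and a vector $e$ with $\ell(e)=1$. The polynomial $\Pi_{x,y}(w)=Aw-q(Aw)e$ satisfies
\begin{equation}\label{gain}
\sigma_x\bigl(y+\Pi_{x,y}(w)\bigr)\ge\sigma_x(y)+c|w|^2
\end{equation}
for small $w$, with $c>0$ locally uniform.

Cover $\Sigma$ by finitely many open sets $O_1,\ldots,O_l\subset D_P\times Y$ carrying
such polynomials $\Pi^i$, with a common constant $c$. Choose continuous functions
$0\le\chi_i\le1$, compactly supported in $O_i$, such that the interiors of the sets
$\{\chi_i=1\}$ cover $\Sigma$. There is $\delta_1>0$ such that for each
$(x,y)\in\Sigma$ some $\chi_i(x,\cdot)$ equals $1$ on the $\delta_1$-ball about $y$.
Fix $\delta>0$ so small that the following holds for $|w|\le\delta$ and
$(x,y)\in\mathrm{supp}\,\chi_i$: the point $y+\Pi^i_{x,y}(w)$ lies in a fixed compact
part of the $i$-th chart, is within $\delta_1/2l$ of $y$, and satisfies \eqref{gain}.

Let $\eta$ and $s_k$ be as in Lemma \ref{L3.1}. For a holomorphic $P$-map $g$ on $D$,
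consider the homotopy
\[
g^t(x)=g(x)+\Pi^i_{x,g(x)}\bigl(t\delta\chi_i(x,g(x))\,s_k(z)\bigr),\qquad t\in[0,1],
\]
which is stationary where $\chi_i(x,g(x))=0$. By \eqref{gain} we have
$\sigma_x(g^t(x))\ge\sigma_x(g(x))$. At $t=1$ the gain is at least $c\delta^2\eta^2$
at every $x\in\di D_P$ with $\chi_i(x,g(x))=1$. Moreover $g^t\to g$ uniformly on
$K_P$ as $k\to\infty$.

The difference $g^1-g$ has the form $\sum_{1\le|\alpha|\le2}a_\alpha s_k^\alpha$, with
continuous coefficients $a_\alpha$ independent of $k$. By Lemmas \ref{L3.2} and
\ref{L3.3}, for large $k$ the map $g^1$ is as close as we wish to a holomorphic
$P$-map. We join the two by geodesics and call the whole operation the $i$-th
{\em push}. A {\em round} consists of the pushes $1,\ldots,l$ in succession.

Starting from $f$, perform $m$ rounds, where $mc\delta^2\eta^2>b-a$. The number of
pushes is fixed in advance. We may therefore choose the successive values of $k$
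so that (iii) holds, each round moves points by less than $\delta_1$, and the
errors in $\sigma_x$ add up to less than both $\e$ and
$\min_{\di D_P}(\sigma_x(f(x))-a)$. Then (ii) holds, and $\sigma_x$ stays above $a$
on the boundary.

Fix $x\in\di D_P$. If the value of $\sigma_x$ exceeds $b$ at the start of some
round, then (i) holds at $x$. Otherwise each round starts in $\Sigma$ and gains at
least $c\delta^2\eta^2$, apart from the errors. Again (i) follows.
\end{proof}

\section{Moving the boundary along a thin set}
Fix a nonempty compact set $L\subset\mathring D$. For a compact set
$Q\subset\di D_P$ put
\[
\capa_L(Q)=\inf_h\ \max_{L_P}|h|,
\]
where $h$ runs over the holomorphic $P$-functions on $D$ with $\re h>0$ on $D_P$ and
$\re h>1$ on $Q$. This set function is monotone and subadditive. If
$\capa_L(Q)<\eta$, the same holds for a compact neighborhood of $Q$. Taking the
preimage under a continuous map of parameter spaces does not increase $\capa_L$.
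If every slice $Q\cap(\di D\times\{p\})$ has capacity zero, then so does $Q$, by a
partition of unity on $P$.

A compact piece of an immersed Legendrian submanifold of $\di D$ has capacity zero.
To see this, take $g$ from (B) and (C), put $h=2\e/(1+\e-g)$ with $\e>0$ small, and
approximate $h$ on $\overline G$ by polynomials.

In the next lemma $P=\T^l$ is a flat torus.

\begin{lemma}\label{L5.1}
Let $S$ be a compact polyhedron of dimension $\le n-1+l$, and let $\eta>0$. Every
continuous map $(\beta,\alpha)\colon S\to\di D\times\T^l$ can be uniformly
approximated by continuous maps whose image has $\capa_L<\eta$.
\end{lemma}

\begin{proof}
After subdividing $S$ finely and perturbing $\alpha$, we may assume that $\alpha$ is
affine and of maximal rank on each simplex. We keep this $\alpha$.

Let $\Delta$ be a simplex. The fibres of $\alpha|_\Delta$ have dimension $\le n-1$.
So $\Delta$ embeds affinely in a cube $I^{n-1}\times I^l$ in such a way that each
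fibre lies in a slice $I^{n-1}\times\{p\}$. Extend $\beta|_\Delta$ to the cube by a
retraction and apply (D). After an arbitrarily small change of $\beta|_\Delta$,
every slice of the image of $\Delta$ lies in an immersed Legendrian cube. This
image therefore has capacity zero. The change extends to an arbitrarily small
change of $\beta$ on $S$.

Treat the simplices one at a time. The condition that the image of the simplices
already treated has capacity $<\eta$ is open. By subadditivity it is preserved at
each step.
\end{proof}

The following lemma, in which $P$ is again arbitrary, is where the dimension
$n+1$ is used for the second time.

\begin{lemma}\label{L5.2}
Let $F\colon\di D_P\times[0,1]\to\R^{n+1}$ be continuous, and let $\e,\eta>0$. There
are a continuous map $F'$ with $|F'-F|<\e$ and a compact set $Q\subset\di D_P$ with
$\capa_L(Q)<\eta$ such that $F'(x,t)\ne0$ whenever $x\notin Q$.
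\end{lemma}

\begin{proof}
Approximate $F$ by $\sum_{i=1}^l\lambda_i(p)F(z,p_i,t)$, where $(\lambda_i)$ is a
partition of unity on $P$. This map factors through
$(\lambda_i)\colon P\to[0,1]^l$. Embed $[0,1]^l$ in $\T^l$ and $[0,1]$ in $S^1$,
then extend and smooth. We may thus assume that $P=\T^l$ and that $F$ is a smooth
map on the closed oriented manifold
\[
W=\di D\times\T^l\times S^1,\qquad \dim W=2n+l .
\]
By the capacity of a compact subset of $W$ we mean that of its projection to
$\di D\times\T^l$.

Choose a regular value $r\in(0,\e/2)$ of $|F|$ and put $W_0=\{|F|\le r\}$. Then $F$
maps $\di W_0$ to the sphere $S^n$ of radius $r$. Call a set $E$ {\em thin} if it is
a compact smooth domain in the interior of $W_0$, possibly empty, of capacity
$<\eta$. Write $M_E=W_0\bs\mathring E$. We claim that for each $j\ge n$ there is a
thin set $E$ such that $F|_{\di W_0}$ extends to a map from the relative
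$j$-skeleton of $(M_E,\di W_0)$ to $S^n$.

For $j=n$ take $E=\emptyset$. Suppose that an extension is given for some $j$, and
put $\pi=\pi_j(S^n)$. The obstruction to extending further is a class
\[
o\in H^{j+1}(M_E,\di W_0;\pi)\cong H_{2n+l-j-1}(W_0,E;\pi).
\]
The isomorphism is Lefschetz duality followed by excision. Both the obstruction
class and the isomorphism are natural with respect to enlarging $E$.

The dual class is the image of a homology class under a map $(S,S')\to(W_0,E)$ of
a compact polyhedral pair, where
\[
\dim S\le2n+l-j-1\le n-1+l .
\]
We may assume that $S$ and $S'$ are mapped into the interiors of $W_0$ and $E$.
By Lemma \ref{L5.1}, a small homotopy of this map of pairs makes the capacity of
its image less than $\eta-\capa_L(E)$. Then $E$ and this image lie in the interior
of a thin set $E'$. The dual class vanishes in the homology of $(W_0,E')$, so $o$
restricts to zero on $(M_{E'},\di W_0)$. Hence an extension exists over the relative
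$(j+1)$-skeleton of this pair. This proves the claim.

For $j=\dim W$ we obtain an extension $\Psi\colon M_E\to S^n$. Choose a continuous
function $\lambda\colon W_0\to[0,1]$ which equals $1$ on $\di W_0$ and vanishes
exactly on $E$. Put $F'=\lambda\Psi$ on $W_0$ and $F'=F$ elsewhere. Then
$|F'-F|\le2r<\e$, and we take for $Q$ the projection of $E$.
\end{proof}

On a set of small capacity, any continuous homotopy can be followed by a
holomorphic map.

\begin{lemma}\label{L5.3}
Let $f$ be a holomorphic $P$-map from $D$ to $Y$. Let
$H\colon D_P\times[0,1]\to Y$ be continuous, with $H(\cdot,t)=f$ for $t\le1/4$.
Given $\e>0$, there are $L$ and $\eta>0$ with the following property. For every
compact set $Q\subset\di D_P$ with $\capa_L(Q)<\eta$ there are a holomorphic $P$-map
$f'$ from $D$ to $Y$ and a continuous function $\theta\colon D_P\to[0,1]$ such that
\[
\theta>3/4\ \text{ on }Q,\qquad d\bigl(f'(x),H(x,\theta(x))\bigr)<\e\ \text{ on }D_P .
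\]
\end{lemma}

\begin{proof}
After shrinking $X$ we may assume that $D$ is $\cO(X)$-convex and that $X$ is a
closed submanifold of $\C^M$. Let $B$ be obtained from $D\times[0,2]$ by rounding the
corner along $\di D\times\{2\}$. Put
\[
\Gamma=\{(z,t\bar z,t):(z,t)\in B\}\subset X\times\C^M\times\C,
\qquad \Gamma_0=D\times\{0\}\times\{0\}.
\]
The set $\Gamma\bs\Gamma_0$ is a totally real submanifold with boundary. The last
coordinate is real on $\Gamma$, so the polynomial hull of $\Gamma$ is the union of
the hulls of its slices. The slice $t=0$ is $\Gamma_0$. Every other slice lies in a
totally real affine subspace $\{w=t\bar z\}$. Hence $\Gamma$ and $\Gamma_0$ are
polynomially convex.

The map $(z,t\bar z,t,p)\mapsto H(z,p,\min\{t,1\})$ extends continuously to a
neighborhood of $\Gamma_P$, by $f(z,p)$ near $\Gamma_0\times P$. By (E) it is
approximated within $\e/2$ on $\Gamma_P$ by a holomorphic $P$-map $\widehat H$.
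Choose $\alpha\in(0,1)$ so small that $\widehat H(z,w,\tau,p)$ is defined and lies
within $\e$ of $H(z,p,\re\tau)$ whenever
\[
(z,p)\in D_P,\quad 0\le\re\tau\le1,\quad|\im\tau|\le2\alpha,\quad|w-\tau\bar z|<\alpha.
\]
Apply Lemma \ref{L3.2} to the components of $\bar z$, with error $\alpha/M$, to get
$L$ and $\delta$. Put $\Lambda=4^{1/\alpha}$ and $\eta=\delta/\Lambda$.

Given $Q$, take $h$ as in the definition of $\capa_L(Q)$ with $|h|<\eta$ on $L_P$,
and set
\[
\tau=1-(1+\Lambda h)^{-\alpha}.
\]
Since $\re h>0$, the number $1-\tau$ has modulus $\le1$ and argument at most
$\alpha\pi/2$ in absolute value. So $0\le\re\tau\le1$, $|\im\tau|\le2\alpha$ and
$|\tau|\le2$. On $Q$ we have $|1-\tau|<1/4$, and on $L_P$ we have
$|\tau|\le\Lambda|h|<\delta$. Hence there is a holomorphic $P$-map $w$ from $D$ to
$\C^M$ with $|w-\tau\bar z|<\alpha$ on $D_P$. Take $\theta=\re\tau$ and
$f'(x)=\widehat H(z,w(x),\tau(x),p)$.
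\end{proof}

\section{Crossing a critical level}
Let $\sigma$ be an exhaustion function on $Y$ as in $(L_n)$. Fix a compact set
$K\subset\mathring D$, a continuous map $g\colon D_P\to Y$, and numbers $a\in\R$ and
$\e>0$. Let $\cM$ be the set of continuous maps $u\colon D_P\to Y$ such that
\begin{equation}\label{M}
d(u,g)<\e\ \text{ on }K_P,\qquad \sigma\circ u>a\ \text{ on }(D\bs\mathring K)_P .
\end{equation}
For $c\ge a$ put $\cM^c=\{u\in\cM:u(\di D_P)\subset Y^c\}$. These sets are open in the
uniform topology, and $\cM^a=\cM$. All our theorems rest on the following result.

\begin{proposition}\label{P6.1}
Let $b\ge a$ and $g\in\cM^b$. If $g$ is joined to a holomorphic $P$-map by a path in
$\cM$, then it is joined to a holomorphic $P$-map by a path in $\cM^b$.
\end{proposition}

\begin{proof}
The given data satisfy strict inequalities on compact sets. After increasing $a$
and $b$ slightly and perturbing $\sigma$, we may assume that $\sigma$ is Morse with
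distinct critical values.

Let $I$ be the set of $c\in[a,b]$ such that $g$ is joined in $\cM^c$ to a holomorphic
$P$-map. This is an interval containing $a$. It is open in $[a,b]$ because paths are
compact. So it suffices to show that $\sup I\in I$. We may assume that $\sup I>a$
and, after adding a constant to $\sigma$, that $\sup I=0$. Choose $\beta>0$ such that
$a<-3\beta$, $g(\di D_P)\subset Y^{3\beta}$, and $[-3\beta,3\beta]$ contains no
critical value except possibly $0$.

{\em Step 1: displacing the critical point.}
Suppose that there is a critical point $q$ with $\sigma(q)=0$. By \eqref{index}
there are smooth coordinates $(\xi,\xi')\in\R^{n+1}\times\R^{2N-n-1}$ centered at
$q$ in which $\sigma$ equals $|\xi|^2$ plus a quadratic form in $\xi'$. Choose a
smooth function $\chi\ge0$ with $\chi(q)>0$, compactly supported in this chart and
in $\{|\sigma|<\beta\}$. For small $e\in\R^{n+1}$ define a diffeomorphism $T_e$ of
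$Y$ and a map $\Xi\colon Y\to\R^{n+1}$ by
\[
T_e(\xi,\xi')=(\xi+\chi e,\xi'),\qquad \Xi=\chi\xi .
\]
If $0$ is a regular value, put $\chi=0$, $T_e=\mathrm{id}$ and $\Xi=0$. In both cases
\begin{equation}\label{shift}
\sigma(T_ey)=\sigma(y)+2\,\Xi(y)\cdot e+\chi(y)^2|e|^2 .
\end{equation}

Multiply the gradient of $\sigma$ by a nonnegative smooth function which is positive
on $\{\sigma=0\}$ and compactly supported in $\{|\sigma|<\beta\}$. Let $\phi_r$ be
the flow of this vector field. For $v=(r,e)\in\R\times\R^{n+1}$ put
\[
\psi_v=\phi_r\circ T_e,\qquad \sigma_v=\sigma\circ\psi_v .
\]
Fix $\mu>0$ so small that for all $v$ in the ball $V=\{|v|\le2\mu\}$ the map $\psi_v$
is a diffeomorphism and $\sigma_v$ has at least $n+1$ positive Levi eigenvalues
everywhere. The maps $\psi_v$ are supported in $\{|\sigma|<\beta\}$, so they preserve
$Y^a$ and $Y^{2\beta}$. The functions $\sigma_v$ have the same critical values as
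$\sigma$.

We claim that there is $\beta'\in(0,\beta)$ such that for all $y\in Y$ and all unit
vectors $\nu\in\R^{n+1}$,
\begin{equation}\label{key}
\sigma(y)\ge-\beta',\quad\Xi(y)\cdot\nu\ge-\beta'
\quad\Longrightarrow\quad\sigma_{(\mu,\mu\nu)}(y)>\beta' .
\end{equation}
By compactness it suffices to check this with $\beta'=0$. In that case
\eqref{shift} gives $\sigma(T_{\mu\nu}y)\ge0$. Equality forces $\chi(y)=0$, and then
$T_{\mu\nu}y=y$ is a regular point of $\sigma$ on the level $0$. The flow $\phi_\mu$
does not decrease $\sigma$, and it strictly increases $\sigma$ at such points. This
proves the claim.

Call $(u,v)$ a {\em good pair} if $u\in\cM$, the map $v\colon\di D_P\to V$ is
continuous, and $\sigma_{v(x)}(u(x))>0$ on $\di D_P$. The pair $(g,0)$ is good.

{\em Step 2: $(g,0)$ is joined through good pairs to a pair $(f_1,v_1)$ with $f_1$
holomorphic.}
Since $-\beta'\in I$, there is a path $H(\cdot,t)$ in $\cM^{-\beta'}$ which equals a
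holomorphic $P$-map for $t\le1/4$ and equals $g$ for $t\ge1/2$. The conditions
\eqref{M} are pointwise. So we can choose $\e'>0$, smaller than the injectivity
radius on the image of $H$, with the following two properties.
\begin{itemize}
\item For every continuous $\theta\colon D_P\to[0,1]$, all continuous maps within $\e'$ of
$x\mapsto H(x,\theta(x))$ belong to $\cM$.
\item If $y$ is in the image of $H$ and $d(y,y')<\e'$, then
$|\sigma_v(y)-\sigma_v(y')|<\beta'$ for all $v\in V$.
\end{itemize}
Let $L$ and $\eta$ be given by Lemma \ref{L5.3} for $H$ and $\e'$. By Lemma
\ref{L5.2} there are a map $F'$ with $|F'-\Xi\circ H|<\beta'$ on
$\di D_P\times[0,1]$ and a compact set $Q$ with $\capa_L(Q)<\eta$ such that
$F'(x,t)\ne0$ for $x\notin Q$. For such $x$ put $\nu=F'/|F'|$. Then
$(\Xi\circ H)\cdot\nu>-\beta'$.

Choose a continuous function $\lambda\colon[0,1]\to[0,1]$ which equals $1$ on
$[0,1/2]$ and $0$ on $[3/4,1]$. The map
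\[
v(x,t)=\lambda(t)\bigl(\mu,\mu\nu(x,t)\bigr)\in V
\]
is well defined and continuous on the set of $(x,t)\in\di D_P\times[0,1]$ with
$x\notin Q$ or $t>3/4$. On this set
\begin{equation}\label{margin}
\sigma_{v(x,t)}(H(x,t))>\beta' .
\end{equation}
For $t\le1/2$ this is \eqref{key}. For $t\ge1/2$ it holds because
$H(x,t)=g(x)\in Y^{3\beta}$.

Lemma \ref{L5.3} gives a holomorphic $P$-map $f_1$ and a function $\theta$ with
$\theta>3/4$ on $Q$, such that $f_1$ is within $\e'$ of $H(x,\theta(x))$. Put
$\theta_s=1-s+s\theta\ge\theta$ for $s\in[0,1]$. The pairs
\[
x\mapsto H(x,\theta_s(x)),\qquad x\mapsto v(x,\theta_s(x))
\]
are well defined and good, and they start at $(g,0)$. Put $v_1(x)=v(x,\theta(x))$.
Keeping $v_1$ fixed, join the last map to $f_1$ by geodesics. The pairs remain good
by \eqref{margin} and the choice of $\e'$.

{\em Step 3: lifting.}
Extend $v_1$ to a continuous map $D_P\to V$, and put $\sigma_x=\sigma_{v_1(x)}$.
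Choose $a_1\in(0,\beta)$ with $\sigma_x(f_1(x))>a_1$ on $\di D_P$. No $\sigma_x$ has a
critical value in $[a_1,3\beta]$. So Lemma \ref{L4.1} applies to $f_1$ and this
interval.

Note that $\{\sigma_x>a\}=Y^a$. If the error in Lemma \ref{L4.1} is small enough,
the resulting homotopy therefore stays in $\cM$ and forms good pairs with $v_1$. It
ends at a holomorphic $P$-map $f_2$ with $\sigma_x(f_2(x))>2\beta$ on $\di D_P$. This
means that $f_2(\di D_P)\subset Y^{2\beta}$.

{\em Step 4: removing the displacement.}
We now have a path $(u_s,v_s)$, $s\in[0,1]$, of good pairs from $(g,0)$ to
$(f_2,v_1)$. Choose a collar $C$ of $\di D$ in $D$, disjoint from $K$, such that
$\sigma\circ f_2>\beta$ on $C_P$. Using a cutoff function, extend the $v_s$ to a path
of maps $D_P\to V$ which vanish outside $C_P$, with $v_0=0$. Put
\[
\wt u_s(x)=\psi_{v_s(x)}(u_s(x)).
\]
These maps agree with $u_s$ on $K_P$, and each $\psi_v$ preserves $Y^a$. So they lie
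in $\cM$, and they lie in $\cM^0$ because the pairs are good. We have $\wt u_0=g$.
Also $\wt u_1=f_2$, since $\psi_v$ is the identity on $Y^\beta$. Hence $0\in I$.
\end{proof}

\section{Extending a holomorphic map across a stable disc}
The geometric part of the next lemma is due to Eliashberg \cite{E} and to Cieliebak
and Eliashberg \cite[Chapter 8]{CE}. Its combination with (E) is the method of
\cite{FS}. We include a proof of the exact statement that we need.

\begin{lemma}\label{L7.1}
Let $\rho$ be a smooth exhaustion function on a Stein manifold $X$, and let
$a<b<b'$. Assume that $\rho$ is strongly plurisubharmonic near $\{a\le\rho\le b'\}$
and has at most one critical point in this set, which is nondegenerate and has its
value in $(a,b)$. Put $W=\{\rho\le a\}$ and $W'=\{\rho\le b\}$. Let
$f\colon X_P\to Y$ be continuous and a holomorphic $P$-map on $W$.

Given $\e>0$, there is a diffeotopy $\phi_t$ of $X$, supported in $\{a<\rho<b'\}$
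and with $\phi_0=\mathrm{id}$, such that
\begin{itemize}
\item[(i)] $\phi_t(W')\subset W'$, and the hypersurfaces $\phi_t(\{\rho=c\})$ are
strongly pseudoconvex for all $c\in[b,b']$ and $t\in[0,1]$,
\item[(ii)] $\mathring W$ is Runge in $\phi_1(\mathring W')$,
\item[(iii)] $f$ is within $\e$ of a holomorphic $P$-map on $\phi_1(W')$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the K\"ahler metric with fundamental form $dd^c\rho$, and let $V=\nabla\rho$.
Let $\Delta\subset\{\rho\ge a\}$ be the stable disc of the critical point, or
$\Delta=\emptyset$ if there is none. We first prove the following.

{\em Claim. For every neighborhood $U$ of $W\cup\Delta$ there are $s\in(a,b)$ and a
continuous function $\wt\rho\le\rho$ on $\{\rho\ge a\}$, equal to $\rho$ near
$\{\rho\ge b\}$, such that $\wt\rho\le a$ on $\Delta$ and $\{\wt\rho\le s\}\subset U$.
On $\{a<\wt\rho\le b'\}$ the function $\wt\rho$ is smooth, has no critical points, and
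has strongly pseudoconvex level sets.}

If $\Delta=\emptyset$, take $\wt\rho=\rho$. Otherwise, note that the time $t$ flow of
$V$ multiplies $d^c\rho$ by $e^t$ and contracts the vectors tangent to $\Delta$. So
$d^c\rho$ vanishes on $T\Delta$, whence $J(T\Delta)\perp T\Delta$. In particular,
$\Delta$ is totally real.

Extend $\Delta$ slightly below the level $a$. Let $r$ be the distance to this disc,
and put $e=\nabla r$. We work in a thin tube $0<r\le r_1$ inside $\{\rho\ge a\}$.
Let $\cT$ and $\cN$ be the tangent and normal spaces of the disc, parallel
transported from the nearest point. Let $\Pi$ be the orthogonal projection onto
$\cN\cap e^\perp$. Then $e\in\cN$, $J\cT\subset\cN$, $V\in\cT+O(r)$, and
\[
\Hess r\,(v,v)=|\Pi v|^2/r+O(|v|^2).
\]
Let $\gamma\ge0$ be a smooth function on $[0,\infty)$ with support in $[0,r_1)$, and
put
\[
\wt\rho=\rho-\int_r^\infty\gamma(t)\,dt,\qquad\text{so that}\qquad
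\nabla\wt\rho=V+\gamma e .
\]
Near the critical point we have $\langle V,e\rangle>0$, since $\Hess\rho$ is positive
on $\cN$ there. Elsewhere in the tube, $|V|$ is bounded below and
$\langle V,e\rangle=O(r)$. So for small $r_1$ and any $\gamma$, the function $\wt\rho$
has no critical points in $\{r>0,\ a\le\rho\le b'\}$.

Let $v$ be a unit vector which is complex tangent to a level set of $\wt\rho$. After
multiplying $v$ by a unimodular scalar we may assume that $\langle Jv,e\rangle=0$. Put
$\alpha=\langle v,e\rangle$ and $q^2=|\Pi v|^2+|\Pi Jv|^2$. The $\cN$-component of
$Jv$ is $\Pi Jv$. Since $J\cT\subset\cN$, the $\cT$-component of $v$ has length at most
$|\Pi Jv|$. Moreover $\gamma\alpha=-\langle V,v\rangle=-\langle JV,Jv\rangle$. Hence
\begin{equation}\label{alpha}
\alpha^2+q^2\ge1,\qquad\gamma^2\alpha^2\le C(q^2+r^2),
\end{equation}
where $C$ does not depend on $\gamma$ or $r_1$. The Levi form
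$\cL(v)=\Hess\wt\rho\,(v,v)+\Hess\wt\rho\,(Jv,Jv)$ satisfies, after increasing $C$
and with $c=1/2C$,
\[
\cL(v)\ge1+\gamma\Bigl(\frac{q^2}r-C\Bigr)+\gamma'\alpha^2
\ge1+\gamma\Bigl(\frac{q^2}{2r}-C-1\Bigr)+\Bigl(\gamma'+\frac{c\gamma^3}r\Bigr)\alpha^2 .
\]
If $\gamma\le1/(2C+2)$, the middle term on the right is $\ge-1/2$. Otherwise
\eqref{alpha} bounds $q$ from below when $r_1$ is small, and the middle term is
nonnegative when $r_1$ is smaller still. Thus the level sets are strongly
pseudoconvex provided that
\begin{equation}\label{ode}
\gamma'\ge-1/4-c\gamma^3/r .
\end{equation}

Fix $r_1$ so small that, in addition, the tube lies in $U\cap\{\rho<b\}$. For
$r>r_0>0$, the function $(c\log(r/r_0))^{-1/2}$ solves $\gamma'=-c\gamma^3/2r$. It
tends to $+\infty$ as $r\downarrow r_0$, and it tends to $0$ in
$\cC^1([r_1/2,r_1])$ as $r_0\to0$. Take $r_0$ small and cut this function off on
$[r_1/2,r_1]$. Truncate it at the height $(b-a)/r_0$, extend it by this constant to
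$[0,r_0]$, and smooth the corner. The resulting $\gamma$ satisfies \eqref{ode} and
$\int_0^\infty\gamma\ge b-a$. So $\wt\rho\le a$ on $\Delta$, and
$\{\wt\rho\le s\}\subset U$ for $s$ close to $a$. This proves the Claim.

The domain $Z=\{\rho<b\}$ is Stein. For large $\lambda$, the function
$\max\{e^{\lambda\wt\rho}-e^{\lambda s},0\}$, extended by zero to $W$, is
plurisubharmonic on $Z$. Its zero set $W\cup\{\wt\rho\le s\}$ is therefore
$\cO(Z)$-convex. As $U$ is arbitrary, $W\cup\Delta$ is $\cO(Z)$-convex too. The
function $\max\{\rho,a'\}$, with $a'<a$ close to $a$, is plurisubharmonic on $Z$. It
shows that $W$ is $\cO(Z)$-convex and that $\mathring W$ is Runge in $Z$.

By (E), the map $f$ is within $\e$ of a holomorphic $P$-map on some neighborhood $U$
of $W\cup\Delta$. Apply the Claim to this $U$, and choose $s'\in(a,s)$. The function
$\wt\rho$ makes the compact set $\{s'\le\wt\rho\le b'\}$ a product over $[s',b']$.
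Take an isotopy of this interval, fixed near its ends, which moves $b$ monotonically
to $s$. The induced diffeotopy $\phi_t$ has all the required properties.
\end{proof}

\section{Proofs of the main results}
Theorem \ref{Main1} follows from Lemma \ref{L2.1} and the next result.

\begin{theorem}\label{T8.1}
Let $(X,J)$ be a Stein manifold of dimension $n\ge1$, and let $Y$ satisfy $(L_n)$.
Let $f\colon X\times P\to Y$ be a proper continuous map which is a holomorphic
$P$-map on a compact $\cO(X)$-convex set $K$, possibly empty. Given $\e>0$, there are
a smooth isotopy of open embeddings $h_t\colon X\to X$ and a proper homotopy
$f^t\colon X\times P\to Y$, $t\in[0,1]$, such that
\begin{itemize}
\item[(a)] $h_0=\mathrm{id}$ and $f^0=f$,
\item[(b)] $t\mapsto h_t^*J$ is a Stein homotopy,
\item[(c)] $f^1(\cdot,p)$ is holomorphic with respect to $\wt J=h_1^*J$ for all
$p\in P$,
\item[(d)] for all $t$ we have $h_t=\mathrm{id}$ near $K$ and $d(f^t,f)<\e$ on $K_P$.
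\end{itemize}
\end{theorem}

\begin{proof}
Choose a strongly plurisubharmonic Morse exhaustion function $\rho$ on $X$ with
distinct critical values. Choose regular values $c_0<c_1<\cdots\to\infty$ with at
most one critical value between any two consecutive ones, and put
$X_j=\{\rho\le c_j\}$. We can arrange that $K\subset\mathring X_0$ and that $f$ is a
holomorphic $P$-map on $X_0$. Choose $c_j'\in(c_j,c_{j+1})$ such that $[c_j,c_j']$
contains no critical value.

Since $f$ is proper, there are numbers $a_0\le a_1\le\cdots\to\infty$ such that the
map $u=f$ satisfies
\begin{equation}\label{adm}
\sigma\circ u>a_i\ \text{ on }(X\bs\mathring X_i)_P\quad\text{for all }i\ge0 .
\end{equation}
Starting from $J_0=J$ and $f_0=f$, we construct complex structures $J_j$ and maps
$f_j\colon X_P\to Y$ with the following properties.
\begin{itemize}
\item[(1)] $J_j$ is the pullback of $J$ by a diffeomorphism supported in
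$\{\rho<c_j'\}$. The levels $\{\rho=c\}$, $c\in[c_j,c_j']$, are strongly
$J_j$-pseudoconvex.
\item[(2)] $f_j$ satisfies \eqref{adm} and is a $J_j$-holomorphic $P$-map on $X_j$.
\end{itemize}

Suppose that $J_j$ and $f_j$ are given. Choose $0<\e_j<2^{-j-1}\e$ so small that all
maps within $\e_j$ of $f_j$ on $X_j\times P$ satisfy the inequalities \eqref{adm} on
that set. Let $\cM$ be defined by \eqref{M} with
\[
D=X_{j+1},\qquad K=X_j,\qquad g=f_j|_{D_P},\qquad a=a_j,
\]
and with $\e_j$ in place of $\e$. Then $g\in\cM^{a_{j+1}}$.

By (1), for large $\lambda$ the function $e^{\lambda\rho}$ is strongly
$J_j$-plurisubharmonic near $\{c_j\le\rho\le c_{j+1}'\}$. Apply Lemma \ref{L7.1} to
this function on $(X,J_j)$, with $W=X_j$, $W'=X_{j+1}$ and the map $f_j$. We obtain a
diffeotopy $\phi_t$ and a holomorphic $P$-map $f'$ on $\phi_1(X_{j+1})$, as close to
$f_j$ as we wish. The structure $J_{j+1}=\phi_1^*J_j$ satisfies (1) and agrees with
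$J_j$ near $X_j$.

The diffeotopy fixes $X_j$ and maps $X_{j+1}\bs\mathring X_j$ into itself. So the path
$f_j\circ\phi_t$ on $D_P$ lies in $\cM$. Continue it by geodesics to
$f'\circ\phi_1$, which is $J_{j+1}$-holomorphic on $D$. Proposition \ref{P6.1},
applied in $(X,J_{j+1})$, now gives a path in $\cM^{a_{j+1}}$ from $g$ to a
$J_{j+1}$-holomorphic $P$-map $f''$ on $D$.

This path keeps $\di D_P$ in $Y^{a_{j+1}}$. Extend it over an exterior collar of $D$
in $\mathring X_{j+2}$, with values in $Y^{a_{j+1}}$, and let it equal $f_j$ beyond
the collar. By a small further deformation we make the final map $f_{j+1}$ equal to
$f''$ on a neighborhood of $D_P$. All maps in the resulting homotopy from $f_j$ to
$f_{j+1}$ satisfy \eqref{adm} and are within $\e_j$ of $f_j$ on $X_j\times P$. This
completes the induction.

Run the $j$-th step during the time interval $[1-2^{-j},1-2^{-j-1}]$, smoothly
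reparametrized, and compose the diffeotopies. On each compact set the composition
is eventually stationary. So it defines a smooth isotopy of open embeddings $h_t$ for
$t\in[0,1]$, and $\wt J=h_1^*J$ agrees with $J_j$ near $X_j$. By Lemma
\ref{L7.1}(i), every $X_i$ is strongly pseudoconvex for every structure $h_t^*J$. For
$t<1$ the map $h_t$ is a diffeomorphism, so $h_t^*J$ is Stein. By Lemma
\ref{L7.1}(ii), $(X,\wt J)$ is an increasing union of Stein domains, each Runge in
the next, so it is Stein as well.

Since $\sum\e_j<\e$, the homotopies converge uniformly on compacts to a homotopy
$f^t$ satisfying (a), (c) and (d). Finally, $\sigma\circ f^t\ge a_i$ on
$(X\bs\mathring X_i)_P$ for all $i$ and $t$. Hence the homotopy is proper.
\end{proof}

The next result, together with Lemma \ref{L2.1}, gives Theorem \ref{Main2}.

\begin{theorem}\label{T8.2}
Let $D$ and $Y$ be as in Theorem \ref{Main2}, and let $f$ be a holomorphic $P$-map
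from $D$ to $Y$. Let $g\colon\mathring D\times P\to Y$ be a proper continuous map
homotopic to $f$. Then $g$ is properly homotopic to a proper map
$\mathring D\times P\to Y$ which is holomorphic in the first variable and approximates
$f$ as closely as desired on a given compact set.
\end{theorem}

\begin{proof}
We use compact sets of the form $K=\{\rho\le-r\}$ with $r>0$ small. Let
$\pi_K\colon D\to K$ be the retraction along a fixed collar of $\di D$. Take
$a_0<\min\sigma$ and $a_j=a_0+j$.

We construct an exhaustion $K_j$ of $\mathring D$, holomorphic $P$-maps $f_j$ on $D$,
and proper maps $g_j$ on $\mathring D\times P$. We require that $f_j=g_j$ on
$K_j\times P$, and that for all $i\le j$ both maps satisfy $\sigma>a_i$ outside
$\mathring K_i\times P$. Let $K_0$ be as large as we wish, and put $f_0=f$. Since $g$
is homotopic to $f$, a compactly supported homotopy takes $g$ to a suitable $g_0$.

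Given the data at stage $j$, choose $K'\supset K_j$ such that
$\sigma\circ g_j>a_{j+1}$ outside $\mathring K'\times P$. Put $u_0=g_j\circ\pi_{K'}$.
Define $\cM$ by \eqref{M} for the map $u_0$, the set $K_j$, the number $a_j$ and a
small $\e_j>0$. Sliding along the collar joins both $u_0$ and $f_j$ to
$f_j\circ\pi_{K_j}$ within $\cM$. By Proposition \ref{P6.1} there is a path $u_t$ in
$\cM^{a_{j+1}}$ from $u_0$ to a holomorphic $P$-map $f_{j+1}$. Choose a large
$K_{j+1}\supset K'$ such that $\sigma\circ u_t>a_{j+1}$ outside
$\mathring K_{j+1}\times P$ for all $t$.

On $K_{j+1}\times P$, deform $g_j$ to $u_0$ by sliding along the collar, and then
follow the path $u_t$. This homotopy keeps $\di K_{j+1}\times P$ in $Y^{a_{j+1}}$. So it
extends to a compactly supported homotopy on $\mathring D\times P$ which maps the
complement of $\mathring K_{j+1}\times P$ to $Y^{a_{j+1}}$. Let $g_{j+1}$ be its final
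map. If $\e_j$ is small enough, the homotopy preserves the inequalities with indices
$i\le j$.

Choose the $\e_j$ with small sum. The concatenated homotopies then converge on
compacts, and their end is the holomorphic map $\lim f_j$. For each $i$, the stages
$j\ge i$ satisfy $\sigma\ge a_i$ outside $\mathring K_i\times P$. The finitely many
earlier stages are compactly supported homotopies of proper maps. Hence the whole
homotopy is proper.
\end{proof}

\begin{theorem}\label{T8.3}
Let $X$ be a Stein manifold of dimension $n$. Assume that $Y$ satisfies $(L_n)$ with
a function $\sigma$ such that $Y^c$ is an Oka manifold for every $c\in\R$. Then every
proper continuous map $X\to Y$ is properly homotopic to a proper holomorphic map.
\end{theorem}

\begin{proof}
We use the following form of the Oka principle \cite[Theorem 1.3]{Frecent}. Let
$K\subset X$ be compact and $\cO(X)$-convex, and let $\Omega\subset Y$ be an Oka domain.
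Let $f\colon X\to Y$ be continuous and holomorphic near $K$, with
$f(\overline{X\bs K})\subset\Omega$. Then $f$ is homotopic to a holomorphic map through
maps which send $\overline{X\bs K}$ to $\Omega$ and approximate $f$ as closely as
desired on $K$.

Repeat the proof of Theorem \ref{T8.1} with $P$ a point and $J_j=J$ for all $j$. Lemma
\ref{L7.1} served there to join $f_j|_{X_{j+1}}$ within $\cM$ to a holomorphic map.
The quoted result, with $K=X_j$ and $\Omega=Y^{a_j}$, provides such a path without
changing $J$. The rest of the proof is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $\sigma$ be a strongly plurisubharmonic exhaustion function on $Y$. Its compact
sublevel sets are $\cO(Y)$-convex. By Kusakabe \cite[Theorem 1.2]{K}, the complement of
a compact $\cO(Y)$-convex set in a Stein manifold with the density property is Oka.
Now apply Theorem \ref{T8.3} and Lemma \ref{L2.1}.
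\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
For $n=1$ the existence statement is known; see \cite{AW}. Let $n\ge2$, and take
$Y=(\C^*)^{n+1}$ with $\sigma(w)=\sum_j(\log|w_j|)^2$. For $c<0$ the set $Y^c=Y$ is Oka.
For $c\ge0$, the exponential map exhibits $Y^c$ as a quotient of $\C^{n+1}\bs S$, where
$S=\{|\re\zeta|^2\le c\}$ is closed and convex.

By \cite[Theorem 1.6]{K}, the complement of a closed polynomially convex set is Oka if
some automorphism maps the set into
$\{(z,w)\in\C^{n-1}\times\C^2:|w|\le C(1+|z|)\}$. The shear which replaces $\zeta_1$ by
$\zeta_1-\zeta_n^2-\zeta_{n+1}^2$ does this for $S$, because on $S$
\[
\re\bigl(\zeta_1-\zeta_n^2-\zeta_{n+1}^2\bigr)\ge|\zeta_n|^2+|\zeta_{n+1}|^2-2c-\sqrt c .
\]
The Oka property descends along holomorphic coverings \cite[Chapter 5]{Fbook}, so $Y^c$
is Oka. By Lemma \ref{L2.1} and Theorem \ref{T8.3} there is a null-homotopic proper
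holomorphic map $X\to Y$. Its logarithm $X\to\C^{n+1}$ has a proper real part.

Conversely, suppose that a holomorphic map $X\to\C^n$ has a proper real part. Then the
map itself is proper, hence finite and surjective. So the fibres of its real part are
noncompact, a contradiction.
\end{proof}

\begin{remark}
Our construction does not control the rank or the injectivity of the maps. In
particular, it does not decide whether Theorems \ref{Main1} and \ref{Main3} hold for
proper embeddings when $n>1$ and $[3n/2]+1\le\dim Y\le2n$. For targets with the density
property this question was raised in \cite{AFRW}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} A.~Alarc\'on and F.~Forstneri\v c, \emph{Families of proper minimal
surfaces}, arXiv:2605.19883.

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley,
2016.

\bibitem{AFRW} R.~Andrist, F.~Forstneri\v c, T.~Ritter and E.~F.~Wold, \emph{Proper
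holomorphic embeddings into Stein manifolds with the density property}, J. Anal. Math.
\textbf{130} (2016), 135--150.

\bibitem{AW} R.~Andrist and E.~F.~Wold, \emph{Riemann surfaces in Stein manifolds with the
density property}, Ann. Inst. Fourier \textbf{64} (2014), 681--697.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back},
Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{CG} B.~J.~Cole and T.~W.~Gamelin, \emph{Tight uniform algebras and algebras of
analytic functions}, J. Funct. Anal. \textbf{46} (1982), 158--220.

\bibitem{Don} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry},
J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem{Dor1} A.~Dor, \emph{Proper holomorphic maps between balls in one co-dimension},
Ark. Mat. \textbf{28} (1990), 49--100.

\bibitem{Dor2} A.~Dor, \emph{Immersions and embeddings in domains of holomorphy}, Trans.
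Amer. Math. Soc. \textbf{347} (1995), 2813--2849.

\bibitem{DF} B.~Drinovec Drnov\v sek and F.~Forstneri\v c, \emph{Strongly pseudoconvex
domains as subvarieties of complex manifolds}, Amer. J. Math. \textbf{132} (2010),
331--360.

\bibitem{E} Y.~Eliashberg, \emph{Topological characterization of Stein manifolds of
dimension $>2$}, Internat. J. Math. \textbf{1} (1990), 29--46.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the h-principle}, Grad.
Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{Fo} J.~E.~Forn\ae ss, \emph{Embedding strictly pseudoconvex domains in convex
domains}, Amer. J. Math. \textbf{98} (1976), 529--569.

\bibitem{Fbook} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed.,
Springer, 2017.

\bibitem{Fsurvey} F.~Forstneri\v c, \emph{Holomorphic embeddings and immersions of Stein
manifolds: a survey}, arXiv:1709.05630.

\bibitem{Fimm} F.~Forstneri\v c, \emph{Proper holomorphic immersions into Stein manifolds
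with the density property}, J. Anal. Math. \textbf{139} (2019), 585--596.

\bibitem{Frecent} F.~Forstneri\v c, \emph{Recent developments on Oka manifolds}, Indag.
Math. \textbf{34} (2023), 367--417.

\bibitem{FS} F.~Forstneri\v c and M.~Slapar, \emph{Stein structures and holomorphic
mappings}, Math. Z. \textbf{256} (2007), 615--646.

\bibitem{Gr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Ha} M.~Hakim, \emph{Applications holomorphes propres continues de domaines
strictement pseudoconvexes de $\C^n$ dans la boule unit\'e de $\C^{n+1}$}, Duke Math. J.
\textbf{60} (1990), 115--133.

\bibitem{HL} G.~M.~Henkin and J.~Leiterer, \emph{Theory of functions on complex manifolds},
Birkh\"auser, 1984.

\bibitem{K} Y.~Kusakabe, \emph{Oka properties of complements of holomorphically convex
sets}, Ann. of Math. \textbf{199} (2024), 899--917.

\bibitem{Ri} T.~Ritter, \emph{A soft Oka principle for proper holomorphic embeddings of open
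Riemann surfaces into $(\C^*)^2$}, arXiv:1403.6630.

\bibitem{Ru} W.~Rudin, \emph{Peak-interpolation sets of class $C^1$}, Pacific J. Math.
\textbf{75} (1978), 267--279.

\bibitem{Siu} Y.-T.~Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent.
Math. \textbf{38} (1976), 89--100.

\bibitem{St} B.~Stens\o nes, \emph{Proper holomorphic mappings from strongly pseudoconvex
domains in $\C^2$ to the unit polydisc in $\C^3$}, Math. Scand. \textbf{65} (1989), 129--139.

\end{thebibliography}
\end{document}
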